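\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Vol}{Vol}

\title{Exact Hausdorff measure of Brownian cut points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $W$ be a Brownian motion in $\R^d$, $d=2,3$, and let $\delta$ be the
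dimension of its set of cut points. Holden, Lawler, Li and Sun constructed
the Minkowski content of this set and found its first two moments. We prove
that the content is a deterministic multiple of the Hausdorff measure with
gauge $r^\delta(\log\log(1/r))^{1-\delta/d}$, and that this measure is a.s.\
positive and finite. We also find the exact Hausdorff gauge of the cut times
and the order of the upper tail of the content. Finally, we show that up to a
constant the content is the only locally defined finite non-atomic measure on
cut points with scaling exponent $\delta$.
\end{abstract}

\section{Introduction}

Let $W(t)$, $t\in\R$, be a standard Brownian motion in $\R^d$. The \emph{cut
times} and \emph{cut points} of a compact interval $I=[a,b]$ are the elements
of
\[
\cT_I=\{t\in I: W[a,t)\cap W(t,b]=\emptyset\}
\quad\text{and}\quad \cA_I=W(\cT_I).
\]
By results of Dvoretzky, Erd\H{o}s and Kakutani \cite{DEK1,DEK2}, every time
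is a cut time when $d\ge4$, and no interior time is when $d=1$. We assume from
now on that $d\in\{2,3\}$. Burdzy \cite{Bur} showed that interior cut times
then exist. Lawler \cite{Law96} proved that, for an exponent $\xi=\xi_d$,
\begin{equation}\label{eq:xi}
\Prob\big[W[0,1-\eps^2]\cap W[1+\eps^2,2]=\emptyset\big]\asymp\eps^\xi ,
\end{equation}
and that $\cT_I$ and $\cA_I$ have dimensions $\delta/2$ and $\delta$. Here and
below
\[
\delta=2-\xi,\qquad \eta=d-\delta .
\]
One has $\xi_2=5/4$ \cite{LSW} and $1/2<\xi_3<1$ \cite{BL,Law98}. Holden,
Lawler, Li and Sun \cite{HLLS} then constructed the Minkowski content of the
cut points, and Gao, Li, Panov and Shiraishi \cite{GLPS} obtained it as the
scaling limit of the counting measure on cut points of random walk. In this
paper we identify the content with a Hausdorff measure and estimate its upper
tail.

We first recall the main theorem of \cite{HLLS}. Let $\mu_{x,y,s}$ be the law
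of the Brownian bridge from $x$ to $y$ of duration $s$, multiplied by the heat
kernel $p_s(y-x)$. Put $\mu_{x,y}=\int_0^\infty\mu_{x,y,s}\,ds$ and
$\mu=\mu_{0,\e}$, where $\e$ is the first coordinate vector. For a path with
set of cut points $\cA$, let
\[
\nu^r(dz)=r^{-\eta}\,1\{\dist(z,\cA)\le r\}\,dz .
\]
By \cite[Theorem 1.3 and Appendix A]{HLLS}, for $\mu$-a.e.\ path the measures
$\nu^r$ converge vaguely on $\R^d\setminus\{0,\e\}$, as $r\downarrow0$, to a
non-atomic measure $\nu$ carried by $\cA$. This is the \emph{Minkowski
content}. Its first moment measure is a positive multiple of
$|z|^{-\eta}|\e-z|^{-\eta}dz$, and $\nu(V)$ has a finite second moment for
small dyadic cubes $V$ away from $0$ and $\e$. We write $\nu^r_I$ and $\nu_I$
for the same objects built from $\cA_I$, and $\lambda_I$ for the measure on
$\cT_I$ whose image under $W$ is $\nu_I$; see Section~\ref{sec:local}.

Our first theorem passes from two moments to all of them, with the correct
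growth.

\begin{thm}\label{thm:tail}
{\rm(i)} There are $c,C\in(0,\infty)$, depending only on $d$, such that for
every bounded Borel set $V$ with interior $V^\circ\ne\emptyset$ and with
$0,\e\notin\overline V$,
\[
-\frac{C}{\Vol(V^\circ)^{\delta/\eta}}
\le\liminf_{t\to\infty}\frac{\log\mu[\nu(V)>t]}{t^{d/\eta}}
\le\limsup_{t\to\infty}\frac{\log\mu[\nu(V)>t]}{t^{d/\eta}}
\le-\frac{c}{\Vol(\overline V)^{\delta/\eta}} .
\]
Moreover $\mu[\nu(V)>0]<\infty$. Consequently
$\mu[\nu(V)^n]^{1/n}\asymp n^{\eta/d}$ for $n\ge1$, with constants depending
on $V$.

{\rm(ii)} There is $\kappa\in(0,\infty)$ such that
\[
\lim_{t\to\infty}t^{-2/\xi}\log\Prob\big[\nu_{[0,1]}(\R^d)>t\big]=-\kappa .
\]
\end{thm}

The second theorem needs a definition. Let $M$ be a measurable map from paths
on $[0,1]$ to finite measures on $[0,1]$. Given $I=[a,a+u]$, apply $M$ to the
path $s\mapsto u^{-1/2}(W(a+us)-W(a))$, carry the result to $I$ by
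$s\mapsto a+us$, and multiply it by $u^{\delta/2}$. Call the outcome $m_I$. We
say that $m=(m_I)$ is a \emph{local measure} if
\begin{itemize}
\item for each $I$, a.s.\ $m_I$ has no atoms and is carried by $\cT_I$;
\item for each pair $J\subset I$, a.s.\ $m_I$ and $m_J$ agree on subsets of
$\cT_I\cap J$.
\end{itemize}
No moment condition, rotation invariance or Markov property is assumed.

\begin{thm}\label{thm:unique}
Every local measure is a deterministic constant multiple of
$\lambda=(\lambda_I)$.
\end{thm}

For a gauge function $\psi$, let $\cH^\psi$ be the corresponding Hausdorff
measure. For small arguments set
\[
h(r)=r^{\delta}\big(\log\log(1/r)\big)^{\eta/d},\qquad
g(s)=s^{\delta/2}\big(\log\log(1/s)\big)^{\xi/2}.
\]
Our main result is the following.

\begin{thm}\label{thm:main}
There are $c_1,c_2\in(0,\infty)$, depending only on $d$, such that for
$I=[0,1]$, with probability one,
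\[
\cH^h(\cA_I\cap V)=c_1\,\nu_I(V)\quad\text{and}\quad
\cH^g(\cT_I\cap E)=c_2\,\lambda_I(E)
\]
for all Borel sets $V\subset\R^d$ and $E\subset\R$. Moreover, a.s.\
$0<\cH^h(\cA_I)<\infty$ and $0<\cH^g(\cT_I)<\infty$. The same statements hold
for $\mu$-a.e.\ path.
\end{thm}

In the plane the gauges are $r^{3/4}(\log\log(1/r))^{5/8}$ and
$s^{3/8}(\log\log(1/s))^{5/8}$. In three dimensions the iterated logarithm has
exponent $(1+\xi)/3$ in space and $\xi/2$ in time. We do not compute $c_1$,
$c_2$ or $\kappa$, and we do not show that the two limits in
Theorem~\ref{thm:tail}(i) are equal.

Here is an outline of the proofs. A path that sweeps a unit cube along a
self-avoiding lattice curve of mesh $\eps$ has content of order
$\eps^{-\eta}$, and this costs $\exp(-C\eps^{-d})$. To see that nothing does
better, we cover the cube by balls of radius $\eps$ and split the path into
excursions from these balls. A ball may be visited many times. However, a cut
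point on one excursion forces the earlier excursions to avoid the later ones,
so that typically only the first few and the last few contribute. The content
of each ball therefore has an exponential moment that is bounded uniformly in
the number of visits. This gives Theorem~\ref{thm:tail}(i).

Next, the separation lemmas let us insert a sweep of about $\log n$ steps near
a typical cut point, at one of the scales between $e^{-n}$ and $e^{-n/2}$.
Each step can be made to carry mass for any given nonzero local measure $m$.
It follows that $\cH^h\le Cm$ on the cut points, while the tail estimate gives
$\lambda\le C\cH^h$. So every nonzero local measure dominates a multiple of
$\lambda$, and no two of them are mutually singular. Theorems~\ref{thm:unique}
and~\ref{thm:main} follow from this.

The closest earlier results concern the SLE trace. Its exact Hausdorff gauge
was found in \cite{OAI}. There too the exponent of the iterated logarithm is
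the codimension divided by the ambient dimension, and large mass comes from
paths that zigzag through a region. Zhan identified the resulting measure with
the Minkowski content \cite{Zh1} and obtained sharp tails for the latter
\cite{Zh2}. These works rely on the domain Markov property and on Green's
function martingales, which we do not use. Axiomatic characterizations of
natural measures on exceptional sets of SLE, including its cut points, appear
in \cite{AS,CL}. The route from tail estimates to Hausdorff measure through
upper densities is classical \cite{CT,TW}, and our insertion of prescribed
pieces of path is in the spirit of Kesten's pattern theorem \cite{Kes}.

Section~\ref{sec:local} collects elementary facts on cut times and local
measures. Section~\ref{sec:ni} recalls the estimates for non-intersecting
paths that we use. The theorems are proved in Section~\ref{sec:proofs}, apart
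from one support lemma, which is proved in the appendix.

We write $B(x,r)$ for the closed ball, $kB$ for the concentric dilate of a
ball $B$, and $\|m\|$ for the total mass of a measure. The letters $I,J$
denote compact intervals. Constants $c,C\in(0,\infty)$ may change from line to
line and depend only on $d$ unless we say otherwise. The relation $\asymp$
means that the ratio of the two sides lies between two such constants.

\section{Cut times and local measures}\label{sec:local}

A time $t\in I$ lies outside $\cT_I$ exactly when $W(u)=W(v)$ for some $u<t<v$
in $I$. Hence $\cT_I$ is compact, and $\cT_I\cap J\subset\cT_J$ for
$J\subset I$. Call $t\in\cT_I$ \emph{proper} if it is interior to $I$ and
$W(s)\ne W(t)$ for all $s\in I\setminus\{t\}$. An interior cut time that is
not proper is an endpoint of a component of $I\setminus\cT_I$. So all but
countably many cut times are proper. These remarks and the next lemma apply to
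any continuous path.

\begin{lemma}\label{lem:local}
Let $t$ be a proper cut time of $I$ that is interior to $J\subset I$. Then
$\cT_I$ and $\cT_J$ coincide near $t$, and $\cA_I$ and $\cA_J$ coincide near
$W(t)$.
\end{lemma}

\begin{proof}
Suppose that $s_k\in\cT_J\setminus\cT_I$ and $s_k\to t$. There are
$u_k<s_k<v_k$ in $I$, not both in $J$, with $W(u_k)=W(v_k)$. A subsequential
limit gives $u\le t\le v$ with $u\ne v$ and $W(u)=W(v)$, which is impossible.
The second claim follows because all times in $I$ at which $W$ is near $W(t)$
are near $t$.
\end{proof}

Let $\Prob_s$ be the law of a Brownian path of duration $s$ started at $0$.
Then
\begin{equation}\label{eq:mix}
\int_{\R^d}\mu_{0,x}\,dx=\int_0^\infty\Prob_s\,ds .
\end{equation}
Also, $\mu_{0,x}$ is $|x|^{2-d}$ times the image of $\mu$ under any linear
similarity taking $\e$ to $x$, with time rescaled by $|x|^2$. A property
invariant under such similarities therefore holds $\mu$-a.e.\ if and only if
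it holds a.s.\ for $W[0,1]$.

In particular, for each fixed $I$, a.s.\ $\nu^r_I$ converges vaguely, away
from the two endpoints of the path, to a non-atomic measure $\nu_I$ carried by
$\cA_I$. This measure is nonzero with positive probability, and it is finite
by Fatou's lemma and Lemma~\ref{lem:first} below. Since $W$ is injective on
proper cut times, $\nu_I$ is the image of a unique measure $\lambda_I$ on
$\cT_I$. By scaling and Lemma~\ref{lem:local}, $\lambda$ is a nonzero local
measure.

Let $m$ be any local measure. The measures $m_J$, for $J$ with rational
endpoints, agree on the intersections of the sets $\cT_J$. They therefore
patch together to one non-atomic measure on $\R$, carried by $\bigcup_J\cT_J$.
For each fixed $I$ its restriction to $\cT_I$ is a.s.\ equal to $m_I$. We use
this restriction as the definition of $m_I$ for all $I$ simultaneously, and we
let $\nu_I$ be the image of $\lambda_I$. Then
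\begin{equation}\label{eq:sub}
m_I|_J\le m_J\qquad\text{for all }J\subset I .
\end{equation}
By Lemma~\ref{lem:local}, for every $I$ the measure $\nu_I$ is the vague limit
of $\nu_I^r$ near each proper cut point. Thus $\lambda_I$ is determined by the
piece of path $W|_I$. It is unaffected by time shifts and time reversal, and
we may apply the strong Markov property to it. Put
\[
X^*(I)=\sup_{J\subset I}\|\lambda_J\| .
\]
By \eqref{eq:sub} it suffices to take rational $J$ in the supremum, and $X^*$
is subadditive over adjacent intervals.

We will use the density theorem of Rogers and Taylor \cite{RT}. Let
$\mathfrak m$ be a finite Borel measure on $\R$ or $\R^d$, let
$\psi\in\{g,h\}$, and set
$D(x)=\limsup_{r\downarrow0}\mathfrak m(B(x,r))/\psi(r)$. For every Borel set
$E$ and every $a>0$,
\begin{equation}\label{eq:RT}
\begin{aligned}
D\le a\text{ on }E&\ \Longrightarrow\ \mathfrak m(E)\le Ca\,\cH^\psi(E),\\
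D\ge a\text{ on }E&\ \Longrightarrow\ \cH^\psi(E)\le Ca^{-1}\,\mathfrak m(E).
\end{aligned}
\end{equation}

\section{Estimates for non-intersecting Brownian paths}\label{sec:ni}

Let $r_j=e^{-j}$ and fix an integer $n$. Let $W^1,W^2$ be independent Brownian
motions started in $B(0,r_n)$. For $j<n$, let $T^i_j$ be the time at which
$W^i$ hits $\partial B(0,r_j)$, and put $T^i_n=0$. Let $\cF_j$ be generated by
the two paths up to these times; this $\sigma$-field grows as $j$ decreases.
For $j<n$ define
\begin{align*}
A_j&=\big\{W^1[0,T^1_j]\cap W^2[0,T^2_j]=\emptyset\big\},\\
\mathrm{Sep}_j&=\big\{\dist\big(W^i(T^i_j),W^{3-i}[0,T^{3-i}_j]\big)
\ge r_j/10\text{ for }i=1,2\big\},
\end{align*}
and let $A_n$ be the sure event. The following three facts come from
\cite{Law95,Law96,LV}. They are collected in \cite[Section 3]{HLLS}, and they
hold uniformly in the starting points.
\begin{itemize}
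\item \textbf{Upper bound.} For $q\le j\le n$,
\begin{equation}\label{eq:up}
\Prob[A_q\mid\cF_j]\le Ce^{-\xi(j-q)} .
\end{equation}
\item \textbf{Separation.} For $j<n$,
\begin{equation}\label{eq:sep}
\Prob[A_{j-1}\cap\mathrm{Sep}_{j-1}\mid\cF_j]\ge c\,\Prob[A_{j-1}\mid\cF_j].
\end{equation}
\item \textbf{Separation at the beginning.} Let $q<j$, and start two
independent Brownian motions at $y_1,y_2\in\partial B(0,r_j)$ with
$|y_1-y_2|\ge r_j/10$. Stop them on $\partial B(0,r_q)$. With probability at
least $ce^{-\xi(j-q)}$ they are disjoint and, for $i=1,2$, the $i$th path
meets $B(0,r_j)$ only inside $B(y_i,r_j/100)$.
\end{itemize}

\begin{lemma}\label{lem:decouple}
{\rm(i)} Let $q\le j'<j\le n$ and $G\in\cF_{j'}$. If
$\Prob[A_{j'}\cap G\mid\cF_j]\le\eps$ a.s., then
\[
\Prob[A_q\cap G]\le C\eps\,e^{\xi(j-j')}e^{-\xi(n-q)} .
\]
{\rm(ii)} For integers $L\ge1$ and $q<j\le n-L$, and for $i=1,2$,
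\[
\Prob\big[A_q\cap\{W^i[T^i_j,T^i_{j-1}]\cap B(0,r_{j+L})\ne\emptyset\}\big]
\le Ce^{-L/2}e^{-\xi(n-q)} .
\]
\end{lemma}

\begin{proof}
For (i), condition on $\cF_{j'}$ and then on $\cF_j$, and apply \eqref{eq:up}
from $j'$ to $q$ and from $n$ to $j$. For (ii), use (i) with $j'=j-1$. If
$d=3$, the return to $B(0,r_{j+L})$ has conditional probability at most
$e^{-L}$. If $d=2$, then after its return $W^i$ must reach $\partial B(0,r_j)$
without hitting $W^{3-i}[0,T^{3-i}_j]$. By the Beurling estimate this has
probability at most $Ce^{-L/2}$.
\end{proof}

\begin{lemma}\label{lem:first}
We have $\sup_{r\le1}\E\|\nu^r_{[0,1]}\|<\infty$.
\end{lemma}

\begin{proof}
Split $[0,1]$ into $n=\lceil r^{-2}\rceil$ equal intervals. For one of them,
$J=[a,b]$, put $D=1+\sqrt n\diam W(J)$ and $s=\min(a,1-b)$. The
$r$-neighborhood of $W(J)$ has volume at most $C(rD)^d$. If $J$ meets
$\cT_{[0,1]}$, then the event $F=\{W[a-s,a)\cap W(b,b+s]=\emptyset\}$ occurs.

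The event $F$ depends on the increments in $J$ only through
$x=\sqrt n\,(W(b)-W(a))$. We have $\E[D^d\mid x]\le C(1+|x|)^d$ and
$(1+|x|)^dp_1(x)\le Cp_2(x)$. Hence $\E[D^d;F]$ is at most $C$ times the
probability of the same event with a gap of duration $2/n$ in place of $1/n$.
By \eqref{eq:xi} and scaling, $\E[D^d;F]\le C(1+ns)^{-\xi/2}$. Summing over
$J$ gives $\E\|\nu^r_{[0,1]}\|\le Cr^{d-\eta}n^{1-\xi/2}\le C$.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Exponential moments}

\begin{prop}\label{prop:exp}
For $u\ge0$, with probability at least $1-Ce^{-u}$,
\begin{equation}\label{eq:modulus}
\|\lambda_I\|\le C|I|^{\delta/2}\big(1+u+\log(1/|I|)\big)
\qquad\text{for all }I\subset[0,1].
\end{equation}
In particular, $X^*([0,1])$ has an exponential tail.
\end{prop}

\begin{proof}
Let $X_k=\|\nu^r_{[0,1]}\|$ with $r=2^{-k/2}$. Since
$\cA_{[0,1]}\subset\cA_{[0,1/2]}\cup\cA_{[1/2,1]}$, scaling gives
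\[
X_{k+1}\le s\,(X_k'+X_k''),\qquad s=2^{-\delta/2}<1,
\]
where $X_k',X_k''$ are independent copies of $X_k$. Choose $K$ so that
$e^{sx}-1\le Kx+\frac18(e^x-1)$ for all $x\ge0$.

The variable $X_0$ is at most a constant times one plus the number of
successive unit displacements that $W$ completes in $[0,1]$. This number has a
geometric tail. By Lemma~\ref{lem:first} we can thus choose $\theta>0$ with
$\E e^{\theta X_0}\le2$ and $K\theta\sup_k\E X_k\le\frac18$. If
$\E e^{\theta X_k}\le2$, then
\[
\E e^{\theta X_{k+1}}\le\big(\E e^{s\theta X_k}\big)^2
\le\big(1+\tfrac18+\tfrac18\big)^2\le2 .
\]
By induction and Fatou's lemma, $\E\exp(\theta\|\lambda_{[0,1]}\|)\le2$.

By scaling and a union bound, outside an event of probability $Ce^{-u}$ we
have $\|\lambda_J\|\le2^{-j\delta/2}(u+j)/\theta$ for all $j\ge0$ and all
dyadic $J\subset[0,1]$ of length $2^{-j}$. The interior of $I$ is a union of
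dyadic intervals, with at most two of each length. Now \eqref{eq:modulus}
follows from \eqref{eq:sub}.
\end{proof}

\subsection{Following a lattice curve}

In this subsection $m$ is a nonzero local measure. The next lemma is proved in
Appendix~\ref{app}.

\begin{lemma}\label{lem:straight}
For every $v\in\R^d\setminus\{0\}$ and $\rho>0$, with positive probability
\[
\sup_{0\le s\le1}|W(s)-W(0)-sv|<\rho\quad\text{and}\quad
m_{[0,1]}\big[\tfrac13,\tfrac23\big]>0 .
\]
\end{lemma}

Let $\beta:[0,N]\to\R^d$ be a self-avoiding nearest-neighbor curve in $\Z^d$,
run at unit speed. Given $p>0$, we say that $W$ \emph{follows} $\beta$ if for
$i=1,\dots,N$,
\[
\sup_{[i-1,i]}|W-\beta|\le\tfrac1{10},\qquad
|W(i)-\beta(i)|\le\tfrac1{20},\qquad
m_{[i-1,i]}\big[i-\tfrac23,i-\tfrac13\big]\ge p .
\]

\begin{prop}\label{prop:follow}
There is $p=p(m)\in(0,1)$ such that, for every such $\beta$ and every starting
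point within $1/20$ of $\beta(0)$, $W$ follows $\beta$ with probability at
least $p^N$. On this event $m_{[0,N]}[i-1,i]\ge p$ for $i=1,\dots,N$.
\end{prop}

\begin{proof}
Consider one step, from $0$ to a neighbor $w$, with $W(0)=x\in B(0,1/20)$.
Pick $y$ with $|x-y|\le1/100$ from a fixed finite subset of $B(0,1/20)$. Apply
Lemma~\ref{lem:straight} with $v=w-y$ and $\rho=1/100$. The resulting event
implies the first two requirements. Only finitely many $v$ occur, so for small
$p$ all three requirements hold with probability at least $p$. The Markov
property gives the bound $p^N$.

If $W$ follows $\beta$ and $W(u)=W(v)$, then $|\beta(u)-\beta(v)|\le1/5$. Since
$\beta$ is self-avoiding, $|u-v|\le\sqrt2/5<1/3$. Hence every cut time of
$[i-1,i]$ in its middle third is a cut time of $[0,N]$.
\end{proof}

By scaling, the same holds for curves in $\eps\Z^d$. A step then takes time
$\eps^2$ and carries mass at least $p\eps^\delta$.

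\subsection{Decomposition into excursions}

An \emph{excursion} of a ball $B$ is a piece of path that runs from a visit to
$B$ until the next hit of $\partial(3B)$. For $x\in B$ and
$y\in\partial(3B)$, let $\Prob^{x,y}$ be the law of an excursion from $x$
conditioned to end at $y$. For an excursion $\omega$, let $Y(\omega)$ be the
value of $X^*$ on the part of $\omega$ before its last visit to $B$. For a
sequence $\omega_1,\dots,\omega_k$ of excursions, let
\begin{equation}\label{eq:Z}
Z=\sum_{i=1}^kY(\omega_i)1_{G_i},\qquad
G_i=\{\omega_j\cap\omega_l=\emptyset\text{ whenever }1<j<i<l<k\}.
\end{equation}
If $\omega_1,\dots,\omega_k$ are the successive excursions of $B$ whose time
intervals meet $I$, then
\begin{equation}\label{eq:nuZ}
\nu_I(B)\le Z .
\end{equation}
Indeed, all of them except possibly $\omega_1$ and $\omega_k$ take place
within $I$. So $\omega_i$ can contain a cut time of $I$ only if $G_i$ occurs.

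\begin{lemma}\label{lem:Z}
There is $\theta_1>0$ with the following property. If $B$ has radius $1$ and
$\omega_1,\dots,\omega_k$ are independent with laws $\Prob^{x_i,y_i}$, then
$\E e^{\theta_1Z}\le C$, uniformly in $k$ and in the endpoints.
\end{lemma}

\begin{proof}
We first bound $Y$. Let $\tau$ be the duration of an unconditioned excursion
from $x$. It has an exponential tail, and
$X^*([0,\tau])\le\sum_{i\le\lceil\tau\rceil}X^*([i-1,i])$. By
Proposition~\ref{prop:exp} and a Chernoff bound, $X^*([0,\tau])$ has an
exponential tail.

Let $\sigma_1<\dots<\sigma_N<\tau$ be the successive times at which the
excursion hits $\partial(2B)$ after a new visit to $B$. The number $N$ has a
geometric tail. On $\{N\ge j\}$, the density of $\Prob^{x,y}$ with respect to
$\Prob^x$ up to time $\sigma_j$ is a ratio of Poisson kernels of $3B$ at two
points of $2B$. It therefore lies in $[c,C]$. Thus
\begin{align*}
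\Prob^{x,y}[Y>u]&\le\sum_{j\ge1}\Prob^{x,y}\big[N\ge j,\ X^*([0,\sigma_j])>u\big]\\
&\le C\,\E^x\big[N;\ X^*([0,\tau])>u\big]\le Ce^{-cu}.
\end{align*}
Hence $y(\theta):=\sup_{x,y}\E^{x,y}e^{\theta Y}$ tends to $1$ as
$\theta\downarrow0$.

Since $d\le3$, two independent Brownian motions started in $B$ intersect
before leaving $2B$ with probability at least $c$. By the same density bound,
any two of our excursions are disjoint with probability at most some $\rho<1$.
Put $k(i)=\max\{0,\min(i-2,k-1-i)\}$. The pairs $(\omega_{i-j},\omega_{i+j})$,
$1\le j\le k(i)$, are independent, so $\Prob[G_i]\le\rho^{k(i)}$.

Let $k^*$ be the largest value of $k(i)$ over those $i$ for which $G_i$
occurs. Then $\Prob[k^*=j]\le2\rho^j$ for all $j\ge0$. On $\{k^*=j\}$, only
the indices with $k(i)\le j$ contribute to $Z$, and there are at most $2j+4$
of them. By the Cauchy--Schwarz inequality,
\[
\E e^{\theta Z}\le\sum_{j\ge0}(2\rho^j)^{1/2}\,y(2\theta)^{j+2},
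\]
which is finite for small $\theta$.
\end{proof}

\begin{prop}\label{prop:upper}
Let $V$ be covered by at most $K$ balls $B_i$ of radius $\eps$ whose centers
are at mutual distance at least $\eps$. Let $W$ start anywhere, let
$\zeta\le\infty$ be a stopping time, and let $\mathsf t$ be the expected time
spent in $\bigcup_i3B_i$ during $[0,\zeta]$. Then
\[
\Prob\Big[\sup_{I\subset[0,\zeta]}\nu_I(V)>CK\eps^\delta\Big]
\le C(1+\eps^{-2}\mathsf t)\,e^{-K}.
\]
\end{prop}

\begin{proof}
By scaling we take $\eps=1$. The balls can be split into a bounded number of
families, in each of which the balls $3B_i$ are disjoint. It suffices to treat
one family. List in chronological order all excursions of its balls made by
$W[0,\infty)$. By the strong Markov property, given the sequence of their
endpoints, they are independent with laws $\Prob^{x,y}$.

For $j_0\le j_1$, let $Z(j_0,j_1)$ be the sum, over the balls of the family,
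of the variables \eqref{eq:Z} formed from the excursions with index in
$[j_0,j_1]$. The summands are conditionally independent. Lemma~\ref{lem:Z}
gives $\E e^{\theta_1Z(j_0,j_1)}\le C^K$, so that
\[
\Prob[Z(j_0,j_1)>C'K]\le e^{-3K}
\]
for a suitable constant $C'$.

Let $N$ be the number of excursions begun by time $\zeta$. Given the past,
each excursion has expected duration at least $c$. The one in progress at time
$\zeta$, if any, has expected remaining duration at most $C$. Hence
$\E N\le C(1+\mathsf t)$.

The excursions that meet a given $I\subset[0,\zeta]$ have consecutive indices,
all at most $N$. By \eqref{eq:nuZ}, the $\nu_I$-mass of the family is at most
$\max_{j_0\le j_1\le N}Z(j_0,j_1)$. With $n=\lceil e^K\rceil$, this maximum
exceeds $C'K$ with probability at most $\E N/n+n^2e^{-3K}$.
\end{proof}

A ball $B$ of radius $r$ can be covered in this way by $C(r/\eps)^d$ balls.
Taking $\eps=Crt^{-1/\eta}$ for large $t$ gives
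\begin{equation}\label{eq:ball}
\Prob\Big[\sup_{I\subset[0,\zeta]}\nu_I(B)>tr^\delta\Big]
\le C(1+r^{-2}\E\zeta)\exp(-ct^{d/\eta}),\qquad t\ge0 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:tail}}

We begin with (i). Let $V_-\subset V^\circ$ be a finite union of disjoint
closed axis-parallel cubes, with total volume $v_-\ge\Vol(V^\circ)/2$. Let
$V_+$ be a finite union of balls $B_i$ that contains a neighborhood of
$\overline V$, has volume $v_+\le2\Vol(\overline V)$, and satisfies
$0,\e\notin2B_i$ for all $i$.

Choose a ball $U$ centered at $\e$ and disjoint from all the $2B_i$. We take
it so small that for each $x\in U$ we have $|x|^\delta\in[1/2,2]$ and there is
a linear similarity $S_x$ with $S_x\e=x$ and $V_-\subset S_xV\subset V_+$. Put
\[
\Psi(V',t)=\E\int_0^\infty1\{W(s)\in U,\ \nu_{[0,s]}(V')>t\}\,ds,
\qquad W(0)=0 .
\]
By \eqref{eq:mix} and scaling,
\begin{equation}\label{eq:Psi}
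c\,\Psi(V_-,2t)\le\Vol(U)\,\mu[\nu(V)>t]\le C\,\Psi(V_+,t/2).
\end{equation}

For small $\eps$, take a self-avoiding curve in $\eps\Z^d$ that starts at $0$,
sweeps the cubes of $V_-$ one after another, and ends within $O(\eps)$ of
$\e$. The connecting parts can be chosen to have $O(1/\eps)$ steps. The curve
then has at most $2v_-\eps^{-d}$ steps, and at least $v_-\eps^{-d}/2$ of them
are at distance more than $\eps$ from the complement of $V_-$. Apply
Proposition~\ref{prop:follow} with $m=\lambda$, and let $s$ range over the
last step. This gives
\[
\Psi\big(V_-,\,pv_-\eps^{-\eta}/3\big)\ge\eps^2p^{2v_-\eps^{-d}} .
\]
Since $1-d/\eta=-\delta/\eta$, the lower bound in (i) follows.

For the upper bound, put $\zeta=\infty$ if $d=3$. If $d=2$, let $\zeta$ be the
infimum of the times by which, for every $i$, the path has made a closed loop
in $2B_i\setminus B_i$ that surrounds $B_i$. In both cases the time spent in a
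fixed bounded set before $\zeta$ has an exponential tail. For $d=2$ this is
because, from any point of that set, all the loops are made within unit time
with probability bounded below.

If $d=2$, $s>\zeta$ and $W(s)\in U$, then $\cA_{[0,s]}\cap V_+=\emptyset$.
Indeed, at any visit to $B_i$, both the past and the future cross the loop
around $B_i$, and one of them contains it. So, with $\mathsf T$ the time spent
in $U$ before $\zeta$,
\[
\Psi(V_+,t)\le\E\Big[\mathsf T;\ \sup_{I\subset[0,\zeta]}\nu_I(V_+)>t\Big].
\]
Taking $t=0$ shows that $\mu[\nu(V)>0]<\infty$. For small $\eps$,
Proposition~\ref{prop:upper} applies to $V_+$ with $K=Cv_+\eps^{-d}$. Together
with the Cauchy--Schwarz inequality it gives
\[
\Psi(V_+,C'v_+\eps^{-\eta})\le C_V\,\eps^{-1}\exp(-cv_+\eps^{-d}).
\]
By \eqref{eq:Psi} this proves the upper bound. The moment estimate follows by
integrating the tail.

For (ii), let $X=\|\lambda_{[0,1]}\|$ and
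\[
f(T)=\log\E\exp\|\lambda_{[0,T]}\|=\log\E\exp(T^{\delta/2}X).
\]
The function $f$ is nondecreasing. It is subadditive by \eqref{eq:sub}, and it
is finite for small $T$ by Proposition~\ref{prop:exp}. Hence $f(T)/T$
converges to some $\Lambda<\infty$. By scaling, and by Jensen's inequality
when $\theta<0$,
\[
\lim_{T\to\infty}T^{-1}\log\E\exp(\theta\|\lambda_{[0,T]}\|)
=\Lambda\max(\theta,0)^{2/\delta},\qquad\theta\in\R .
\]
Proposition~\ref{prop:follow} for a straight curve shows that the limit is at
least $\theta p+\log p$ for $\theta>0$. So $\Lambda>0$. The limit is
differentiable in $\theta$ because $\delta<2$. The G\"artner--Ellis theorem
\cite[Theorem 2.3.6]{DZ} yields
\[
T^{-1}\log\Prob\big[\|\lambda_{[0,T]}\|>T\big]\to-\kappa,\qquad
\kappa=\sup_{\theta\ge0}(\theta-\Lambda\theta^{2/\delta})\in(0,\infty).
\]
This probability equals $\Prob[X>T^{\xi/2}]$, which proves (ii). \qed

\subsection{Density at a typical cut time}

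The aim of this subsection is the following comparison.

\begin{prop}\label{prop:compare}
Let $m$ be a nonzero local measure and $I=[0,1]$. There is a deterministic
$C=C(m)$ such that a.s., for all Borel $E\subset\cT_I$,
\[
C^{-1}\lambda_I(E)\le\cH^h(W(E))\le Cm_I(E),\qquad
C^{-1}\lambda_I(E)\le\cH^g(E)\le Cm_I(E).
\]
\end{prop}

Fix an integer $q\ge1$ and let $n$ be large. Let $\cJ_n$ be the set of
intervals $[i\Delta_n,(i+1)\Delta_n]$, $i\in\Z$, where
$\Delta_n=r_n^2n^{-4}$. For $J=[a,b]\in\cJ_n$ set
\[
W^1(s)=W(a-s)-W(a),\qquad W^2(s)=W(b+s)-W(a),\qquad s\ge0 .
\]
We condition on the increments of $W$ in $J$, and assume that
$\diam W(J)\le r_n$. Then $W^1,W^2$ are as in Section~\ref{sec:ni}, and we use
the notation from there.

Let $p=p(m)$ be as in Proposition~\ref{prop:follow}. For a small
$\alpha=\alpha(m)>0$ chosen below, put
\[
L=\lceil20\log n\rceil,\qquad
\ell=\lfloor(\alpha\log n)^{1/d}\rfloor,\qquad
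k=\lceil\log(100\ell)\rceil .
\]
For large $n$ we have $\ell\ge2$ and $k+1\le L$. For $n/2\le j<n$ define
\begin{align*}
\sigma_j&=\min\big\{T^2_{j-1-k},\ T^2_{j-1}+C_0\ell^dr_{j-1}^2\big\},\\
S_j&=\Big\{m_{[a,\,b+T^2_{j-2L}]}[b,b+\sigma_j]\ge p(\ell^d-1)r_{j-1}^\delta\Big\},
\end{align*}
where $C_0$ is a large constant. Note that $S_j\in\cF_{j-2L}$.

\begin{lemma}\label{lem:attempt}
If $\alpha$ is small enough, then for large $n$ and $n/2\le j<n$,
\[
\Prob[A_q\cap S_j\mid\cF_j]\ge n^{-1/2}\,\Prob[A_q\mid\cF_j].
\]
\end{lemma}

\begin{proof}
Measure length in units of $r_{j-1}$ and time in units of $r_{j-1}^2$. Put
$R=e^k$ and $R'=\lfloor R\rfloor-1$. We impose four conditions in turn.

\emph{Step 1.} The event $A_{j-1}\cap\mathrm{Sep}_{j-1}$ occurs. By
\eqref{eq:sep}, this has conditional probability at least
$c\,\Prob[A_{j-1}\mid\cF_j]$. Let $x_1,x_2$ be the two endpoints on the unit
sphere.

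\emph{Step 2.} Join $x_1$ to $-3\e$ and $x_2$ to $3\e$ by disjoint arcs
through the shell $\{1<|x|<3\}$, and continue along the axis to $-5\e$ and
$5\e$. We ask each path to stay close to its arc for a duration in $[1,2]$.
For $W^2$ we choose this duration so that it ends at an integer time of $W$.
Precisely, we require that:
\begin{itemize}
\item the two new pieces are disjoint and lie in $B(0,6)$;
\item the $i$th piece meets $B(0,1)$ only inside $B(x_i,1/20)$;
\item outside $B(0,4)$, the first piece lies in $\{x\cdot\e<0\}$ and the
second in $\{x\cdot\e>0\}$;
\item they end within $1/20$ of $-5\e$ and $5\e$, respectively.
\end{itemize}
The pairs $(x_1,x_2)$ with $|x_1-x_2|\ge1/10$ form a compact set, so this has
probability at least $c$.

\emph{Step 3.} The path $W^1$ follows the straight lattice curve from $-5\e$
to $-R'\e$. The path $W^2$ follows a self-avoiding lattice curve $\beta$ of
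the following form. It runs straight from $5\e$ to $10\e$, and then sweeps the
cube $Q=10\e+\{0,\dots,\ell-1\}^d$ one layer $\{x\cdot\e=\text{const}\}$ at a
time. It returns to the axis within $\{x\cdot\e=10+\ell\}$ and runs along the
axis to $R'\e$. After this, $W^1$ and $W^2$ hit $\partial B(0,R)$ before
leaving $B(-R\e,5)$ and $B(R\e,5)$, respectively. Both curves have at most
$C\ell^d$ steps. By Proposition~\ref{prop:follow}, this has probability at
least $cp^{C\ell^d}$.

\emph{Step 4.} From $\partial B(0,R)$ until the times $T^i_q$, the two paths
are disjoint, and each meets $B(0,R)$ only within $R/100$ of the point where
it first hit the sphere. By separation at the beginning, this has probability
at least $ce^{-\xi(j-q)}$.

These four conditions imply $A_q$. Now consider one of the $\ell^d-1$ steps of
$\beta$ inside $Q$. By Proposition~\ref{prop:follow}, it carries mass at least
$p$ of cut times of the piece of path that follows $\beta$. These are also cut
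times of $[a,b+T_q^2]$, for two reasons. First, the path from time $a$ to the
start of $\beta$ lies in $B(0,6)$, which is not visited again once the sweep
has begun. Second, the path up to the end of the sweep lies in $B(0,R/2)$,
which is not visited after the end of $\beta$. The sweep ends before time
$b+\sigma_j$ if $C_0$ is large. Hence $S_j$ occurs.

We have shown that
\[
\Prob[A_q\cap S_j\mid\cF_j]\ge c\,p^{C\ell^d}e^{-\xi(j-q)}\,
\Prob[A_{j-1}\mid\cF_j].
\]
On the other hand, \eqref{eq:up} gives
$\Prob[A_q\mid\cF_j]\le Ce^{-\xi(j-q)}\Prob[A_{j-1}\mid\cF_j]$. It remains to
choose $\alpha$ so that $p^{C\ell^d}\ge n^{-1/3}$.
\end{proof}

For a large constant $H$, consider the following conditions. The first three
are required for both $i=1$ and $i=2$.
\begin{itemize}
\item[(G1)] $W^i[T^i_j,T^i_{j-1}]\cap B(0,r_{j+L})=\emptyset$ for
$q<j\le n-L$.
\item[(G2)] $T^i_j-T^i_{j+1}\le Hr_j^2\log n$ for $q\le j<n$.
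\item[(G3)] $T^i_{n-L-1}\ge r_n^2$; the total content of the cut points of
$W^i[0,r_n^2]$ is at most $Hg(r_n^2)$; and the content of the cut points of
$W^i[0,T^i_{n-L-1}]$ in $B(0,2r_n)$ is at most $Hh(r_n)$.
\item[(G4)] $S_j$ occurs for some $j$ with $n/2\le j<n$.
\end{itemize}
Call $J\in\cJ_n$ \emph{$q$-bad} if $\diam W(J)\le r_n$, the event $A_q$
occurs, and one of (G1)--(G4) fails.

\begin{lemma}\label{lem:bad}
There is $H$, depending only on $d$, such that
$\Prob[J\text{ is $q$-bad}]\le C(q,m)\,e^{-\xi n}n^{-8}$ for all large $n$.
\end{lemma}

\begin{proof}
For (G1), sum Lemma~\ref{lem:decouple}(ii) over $j$, using
$e^{-L/2}\le n^{-10}$.

For (G2), the $j$th inequality fails with probability at most $Cn^{-cH}$,
given $\cF_{j+1}$. Apply Lemma~\ref{lem:decouple}(i) and sum over $j$.

The event in (G3) belongs to $\cF_{n-L-1}$. By a Gaussian estimate,
Theorem~\ref{thm:tail}(ii) and \eqref{eq:ball}, it fails with probability at
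most
\[
C\exp(-ce^{2L})+C\exp(-cH^{2/\xi}\log n)+Ce^{2L}\exp(-cH^{d/\eta}\log n).
\]
Applying Lemma~\ref{lem:decouple}(i) between $n$ and $n-L-1$ costs a factor
$Ce^{\xi L}$. Since $e^L\le Cn^{20}$, a large $H$ suffices.

For (G4), let $j_1>\dots>j_N$ be the terms of the sequence
$n-1,n-1-2L,n-1-4L,\dots$ that are at least $n/2$. Then $N\ge n/(5L)$. The
events $S_{j_1},\dots,S_{j_{i-1}}$ belong to $\cF_{j_i}$. Conditioning on
$\cF_{j_N},\dots,\cF_{j_1}$ in turn and using Lemma~\ref{lem:attempt}, we get
\[
\Prob\big[A_q\cap S_{j_1}^c\cap\dots\cap S_{j_N}^c\big]
\le(1-n^{-1/2})^N\,\Prob[A_q]
\le C(q)\,e^{-\xi n}\exp\big(-c\sqrt n/\log n\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compare}]
Let $\cN$ be the set of $t\in I$ that, for some $q$, lie in a $q$-bad interval
of $\cJ_n$ for infinitely many $n$. Put $\phi(s)=s^{\delta/2}\log^2(1/s)$. We
have $\phi(\Delta_n)/\Delta_n\le Ce^{\xi n}n^6$. By Lemma~\ref{lem:bad}, for
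each $q$, the sum of $\phi(|J|)$ over all large $n$ and all $q$-bad
$J\in\cJ_n$ that meet $I$ has finite expectation.

By \eqref{eq:modulus} and L\'evy's modulus of continuity, a.s.\ each of
$\lambda_I(J)$, $g(|J|)$ and $h(\diam W(J))$ is at most $\phi(|J|)$ for all
short $J$ that meet $I$. Therefore, a.s.,
\begin{equation}\label{eq:null}
\lambda_I(\cN)=\cH^g(\cN)=\cH^h(W(\cN))=0 .
\end{equation}

Let $t\notin\cN$ be a proper cut time of $I$. Choose $q$ so that, within $I$,
the path leaves $B(W(t),2r_q)$ both before and after $t$. For each large $n$,
pick $J=[a,b]\in\cJ_n$ containing $t$. Then $\diam W(J)\le r_n$ by L\'evy's
modulus. The interval $I_n=[a-T^1_q,b+T^2_q]$ is contained in $I$ and contains
a neighborhood $J_0$ of $t$ that does not depend on $n$. Since $t$ is proper,
$A_q$ occurs. So (G1)--(G4) hold for all large $n$.

\emph{Upper bounds on the density.} Since $t$ is proper, for large $n$ all
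visits to $B(W(a),2r_n)$ during $I$ occur in $I_n$. By (G1), they occur in
$[a-T^1_{n-L-1},b+T^2_{n-L-1}]$. Also $\|\lambda_J\|=o(r_n^\delta)$ by
\eqref{eq:modulus}, because $\delta>1/2$. Hence \eqref{eq:sub} and (G3) give
\[
\nu_I\big(B(W(t),r_n)\big)\le3Hh(r_n),\qquad
\lambda_I[t-r_n^2,t+r_n^2]\le3Hg(r_n^2).
\]
Thus the upper $h$-density of $\nu_I$ at $W(t)$ and the upper $g$-density of
$\lambda_I$ at $t$ are bounded by a deterministic constant.

\emph{Lower bounds on the density.} Let $j$ be given by (G4), and put
$r=r_{j-1}$ and
\[
F=\cT_{[a,\,b+T^2_{j-2L}]}\cap[b,b+\sigma_j].
\]
The path $W[a,b+\sigma_j]$ lies in $B(W(a),e^kr)\subset B(W(a),r_{j-L})$. By
(G1), this ball is not visited during $[b+T^2_{j-2L},b+T^2_q]$. Together with
$A_q$, this shows that $F\subset\cT_{I_n}$.

By (G2), $T^2_{j-1}\le2Hr^2\log n$. Since $\log n\le C(m)\ell^d$, we get
\[
F\subset[t-s,t+s],\quad s=C(m)\ell^dr^2,\qquad
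W(F)\subset B(W(t),\rho),\quad\rho=2e^kr\le C\ell r .
\]
Both $s$ and $\rho$ tend to $0$ as $n\to\infty$. For large $n$ we thus have
$F\subset\cT_{J_0}$, and then $F\subset\cT_I$ by Lemma~\ref{lem:local}. So
$m_I(F)\ge p\ell^dr^\delta/2$. On the other hand, $\log\log(1/\rho)$ and
$\log\log(1/s)$ are at most $C(m)\ell^d$. Hence
\[
h(\rho)\le C(m)(\ell r)^\delta\ell^{\eta}=C(m)\ell^dr^\delta,\qquad
g(s)\le C(m)(\ell^dr^2)^{\delta/2}\ell^{d\xi/2}=C(m)\ell^dr^\delta .
\]
Thus the upper $g$-density of $m_I$ at $t$ and the upper $h$-density of its
image at $W(t)$ are at least a deterministic $c(m)>0$.

These bounds hold at every cut time outside $\cN$ and a countable set, and $W$
is injective on the remaining cut times. The proposition now follows from
\eqref{eq:RT} and \eqref{eq:null}.
\end{proof}

\subsection{Proof of Theorems \ref{thm:unique} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
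Let $m$ be a local measure and $a\ge0$. Taking the positive part of a signed
measure commutes with restriction and with scaling. So $(m_I-a\lambda_I)^+$
and $(a\lambda_I-m_I)^+$ define local measures, and they are mutually
singular. If both were nonzero, then by Proposition~\ref{prop:compare} both
would a.s.\ dominate a positive multiple of $\lambda_I$. This is impossible,
since $\lambda_I\ne0$ with positive probability.

Hence for each $a\ge0$, either $m_I\ge a\lambda_I$ a.s.\ or
$m_I\le a\lambda_I$ a.s. Let $a^*$ be the supremum of those $a$ for which the
first alternative holds. It is finite because $m_I$ is a finite measure. Then
$a^*\lambda_I\le m_I\le a\lambda_I$ a.s.\ for every $a>a^*$, and so
$m_I=a^*\lambda_I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider
\[
E\mapsto\cH^h\big(W(E\cap\cT_I)\big)\quad\text{and}\quad
E\mapsto\cH^g(E\cap\cT_I).
\]
Both are non-atomic measures, since $W$ is injective on $\cT_I$ outside a
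countable set. By Proposition~\ref{prop:compare} with $m=\lambda$, both are
comparable to $\lambda_I$, and in particular finite. They are measurable
functions of the path, because the Hausdorff measure of a compact set can be
computed from a countable family of finite open covers. They have the required
scaling, because $h(ur)/h(r)\to u^\delta$ and $g(us)/g(s)\to u^{\delta/2}$ at
$0$. The restriction property is immediate. So both are nonzero local
measures, and Theorem~\ref{thm:unique} gives the two identities.

It remains to show that $\lambda_{[0,1]}\ne0$ a.s. We use a second moment
argument over scales, as in the dimension theorem of \cite{Law96}. Let
$W(0)=0$, and let $\tau_k$ be the first positive time at which $W$ hits
$\partial B(0,r_k)$. For $k\ge2$ put
\[
F_k=\{\lambda_{[0,\tau_{k-1}]}[0,\tau_k]>0\},\qquad
G_k=\{W[\tau_{k-1},\tau_0]\cap B(0,r_k)=\emptyset\}.
\]
On $F_k\cap G_k$ we have $\lambda_{[0,\tau_0]}[0,\tau_k]>0$. By scaling,
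$\Prob[F_k]$ does not depend on $k$. It is positive by
Proposition~\ref{prop:follow}, applied to a straight curve of small mesh.

The event $G_k$ is independent of the path up to time $\tau_{k-1}$. Its
probability $\pi_k$ equals $1/k$ if $d=2$ and is at least $c$ if $d=3$. For
$l<k$, the strong Markov property at $\tau_{l-1}$ gives
$\Prob[G_k\cap G_l]\le\pi_{k-l+1}\pi_l$. Hence $\sum_k\pi_k=\infty$ and
\[
\sum_{2\le k,l\le n}\Prob[F_k\cap G_k\cap F_l\cap G_l]
\le C\Big(\sum_{2\le k\le n}\Prob[F_k\cap G_k]\Big)^2 .
\]
By the Kochen--Stone lemma \cite{KS}, with positive probability $F_k\cap G_k$
occurs for infinitely many $k$. In that case $0$ is in the support of
$\lambda_{[0,\tau_0]}$.

The path a.s.\ never returns to $W(0)$. As in Lemma~\ref{lem:local}, any two
of the sets $\cT_{[0,s]}$, $s>0$, therefore coincide near $0$. So the event
that $0$ is in the support of $\lambda_{[0,s]}$ does not depend on $s$. By
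Blumenthal's zero-one law it has probability one.

The statements for $\mu$ follow from \eqref{eq:mix}.
\end{proof}

\appendix
\section{Straightening a path around a cut time}\label{app}

We prove Lemma~\ref{lem:straight}. Let $W(0)=0$ and $I_0=[1/3,2/3]$. With
positive probability $m_{I_0}\ne0$. On this event the support of $m_{I_0}$ is
uncountable, so it contains a proper cut time $t$ of $I_0$.

For small $r>0$, let $[\sigma,\tau]\subset I_0$ be the interval around $t$
that ends, on each side, at the first hit of $\partial B(W(t),r)$. It shrinks
to $t$ as $r\downarrow0$. Translate $W|_{[\sigma,\tau]}$ so that $W(t)$ moves
to $z=tv$. The two ends of this piece are distinct points of
$\partial B(z,r)$. Join them to $z-2rv/|v|$ and $z+2rv/|v|$, respectively, by
disjoint arcs through the shell $\{r<|x-z|<2r\}$. Run these arcs during
$[\sigma-r,\sigma]$ and $[\tau,\tau+r]$. Complete the path by two straight
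segments run at constant speed, one from $0$ and one to $v$.

This gives a continuous path $\gamma:[0,1]\to\R^d$ for which $t$ is a proper
cut time. The difference $\gamma-W$ vanishes at $0$ and is constant on
$[\sigma,\tau]$. If $r$ is small, then $\sup_s|\gamma(s)-sv|<\rho$.

Take a rational interval $J\subset[\sigma,\tau]$ with $t$ in its interior. By
compactness, $|\gamma(u)-\gamma(u')|$ is bounded below over all pairs
$u\le t\le u'$ that do not both lie in $J$. So $t$ remains a proper cut time
if we perturb $\gamma$ by a uniformly small function that is constant on $J$.
We can therefore find a piecewise linear $\varphi$, with rational nodes and
values, such that $\varphi(0)=0$, $\varphi$ is constant on $J$, $t$ is a
proper cut time of $W+\varphi$ on $[0,1]$, and
\begin{equation}\label{eq:A1}
\sup_{0\le s\le1}|W(s)+\varphi(s)-sv|<\rho .
\end{equation}
By Lemma~\ref{lem:local}, the set $\cT_{[0,1]}(W+\varphi)$ of cut times of
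$W+\varphi$ coincides with $\cT_J$ near $t$. By \eqref{eq:sub}, $t$ is in the
support of $m_J$. Hence
\begin{equation}\label{eq:A2}
m_J\big(\cT_{[0,1]}(W+\varphi)\big)>0 .
\end{equation}

There are only countably many pairs $(J,\varphi)$. So for some deterministic
pair, \eqref{eq:A1} and \eqref{eq:A2} hold with positive probability. The
measure $m_J$ is the same for $W$ and $W+\varphi$, since they have the same
increments in $J$. By the Cameron--Martin theorem, the laws of $W$ and
$W+\varphi$ are equivalent. Therefore, with positive probability,
$\sup_s|W(s)-sv|<\rho$ and $m_{[0,1]}(J)=m_J(\cT_{[0,1]})>0$. \qed

\begin{thebibliography}{99}

\bibitem{AS} T. Alberts and S. Sheffield. The covariant measure of SLE on the
boundary. \emph{Probab. Theory Related Fields} 149 (2011).

\bibitem{Bur} K. Burdzy. Cut points on Brownian paths. \emph{Ann. Probab.} 17
(1989), 1012--1036.

\bibitem{BL} K. Burdzy and G. F. Lawler. Nonintersection exponents for
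Brownian paths II. \emph{Ann. Probab.} 18 (1990), 981--1009.

\bibitem{CL} G. Cai and X. Li. On natural measures of SLE- and CLE-related
random fractals. arXiv:2205.01584.

\bibitem{CT} Z. Ciesielski and S. J. Taylor. First passage times and sojourn
times for Brownian motion in space and the exact Hausdorff measure of the
sample path. \emph{Trans. Amer. Math. Soc.} 103 (1962).

\bibitem{DZ} A. Dembo and O. Zeitouni. \emph{Large Deviations Techniques and
Applications}, 2nd ed. Springer, 1998.

\bibitem{DEK1} A. Dvoretzky, P. Erd\H{o}s and S. Kakutani. Double points of
paths of Brownian motion in $n$-space. \emph{Acta Sci. Math. Szeged} 12
(1950).

\bibitem{DEK2} A. Dvoretzky, P. Erd\H{o}s and S. Kakutani. Nonincrease
everywhere of the Brownian motion process. \emph{Proc. 4th Berkeley Symp.},
vol.~II, 1961.

\bibitem{GLPS} Y. Gao, X. Li, P. Panov and D. Shiraishi. Scaling limit of the
occupation measure of random walk cut points. arXiv:2310.09592.

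\bibitem{HLLS} N. Holden, G. F. Lawler, X. Li and X. Sun. Minkowski content of
Brownian cut points. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 58
(2022); arXiv:1803.10613.

\bibitem{Kes} H. Kesten. On the number of self-avoiding walks. \emph{J. Math.
Phys.} 4 (1963).

\bibitem{KS} S. Kochen and C. Stone. A note on the Borel--Cantelli lemma.
\emph{Illinois J. Math.} 8 (1964).

\bibitem{Law95} G. F. Lawler. Nonintersecting planar Brownian motions.
\emph{Math. Phys. Electron. J.} 1 (1995).

\bibitem{Law96} G. F. Lawler. Hausdorff dimension of cut points for Brownian
motion. \emph{Electron. J. Probab.} 1 (1996), no.~2.

\bibitem{Law98} G. F. Lawler. Strict concavity of the intersection exponent
for Brownian motion in two and three dimensions. \emph{Math. Phys. Electron.
J.} 4 (1998).

\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner. Values of Brownian
intersection exponents II: plane exponents. \emph{Acta Math.} 187 (2001).

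\bibitem{LV} G. F. Lawler and B. Vermesi. Fast convergence to an invariant
measure for non-intersecting 3-dimensional Brownian paths. \emph{ALEA} 9
(2012).

\bibitem{OAI} OpenAI. An explicit exact Hausdorff gauge for SLE. Preprint,
September 2026, \texttt{github.com/openai/math}.

\bibitem{RT} C. A. Rogers and S. J. Taylor. Functions continuous and singular
with respect to a Hausdorff measure. \emph{Mathematika} 8 (1961).

\bibitem{TW} S. J. Taylor and J. G. Wendel. The exact Hausdorff measure of the
zero set of a stable process. \emph{Z. Wahrsch. Verw. Gebiete} 6 (1966).

\bibitem{Zh1} D. Zhan. An exact Hausdorff measure as natural length for SLE.
arXiv:2610.15066.

\bibitem{Zh2} D. Zhan. Exponential integrability of SLE Minkowski content.
arXiv:2611.34878.

\end{thebibliography}
\end{document}
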